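\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,slashed}
\usepackage[all]{xy}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\sH}{\mathsf H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\DInd}{\text{\rm D-Ind}}
\newcommand{\FHT}{\mathrm{FHT}}
\newcommand{\ext}{{\textstyle\bigwedge}}

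\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[The Freed--Hopkins--Teleman theorem for noncompact Lie groups]
{Tempered representations of loop groups and the Freed--Hopkins--Teleman theorem for noncompact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a maximal compact subgroup of a connected semisimple Lie group $G$ whose centre is finite and whose fundamental group has no torsion. We prove a no-ghost theorem for the loop group $LG$: a positive energy module induced from any unitary representation in the weakly good range carries an indefinite form, but its $LK$-multiplicity spaces are positive definite. We use this to construct Dirac induction from the Verlinde group of $LK$ to the $K$-theory of the tempered positive energy representations of $LG$, and show that it is an isomorphism. For linear $G$ we identify the latter group with the twisted equivariant $K$-theory of $G$. This extends the Freed--Hopkins--Teleman theorem to noncompact groups and proves a precise form of a conjecture of Fok and Mathai. An appendix contains the loop group version of Vogan's theorem on lowest $K$-types.
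\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $K$ be a compact connected Lie group whose fundamental group has no torsion, and let $\tau$ be a positive twist for the conjugation action of $K$ on itself. Freed, Hopkins and Teleman \cite{FHT} constructed an isomorphism $\FHT\colon R^\tau(LK)\to K_K^\bullet(K,\tau)$. Its source is generated by the positive energy representations of the loop group, at level $\tau$ minus the adjoint shift. Suppose now that $K$ is maximal compact in a connected semisimple Lie group $G$ with finite centre, and that $\tau$ and its level extend to $G$. Fok and Mathai \cite{FM} defined a map
\[q\colon K_K^\bullet(K,\tau)\longrightarrow K_\bullet(\Gamma_0(\tau)\rtimes_r G)\]
and showed that it is an isomorphism when $G$ is linear. They left open the representation-theoretic half of the story. In \cite[Conjecture A.7]{FM} they proposed that the target of $q$ describes the tempered positive energy representations of $LG$, in a sense to be determined, and that $q$ is a Dirac induction for loop groups.

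The goal of this paper is to make that conjecture precise and to prove it. The basic difficulty is that the Killing form has opposite signs on the summands of $\fg=\fk\oplus\fp$. A positive energy module of nonzero level therefore contains vectors of negative norm, and offers no Hilbert space on which a Dirac operator could have an index.

Our first main result, Theorem \ref{noghost}, removes this difficulty. For $t\in K$, the $t$-twisted loop algebra is isomorphic to the untwisted one, and its zero modes form the Lie algebra of the centralizer $G_t$. Let $V(\pi)$ be the module of negative level induced from a unitary projective representation $\pi$ of $G_t$ in the weakly good range. We show that \emph{the invariant form on $V(\pi)$ is positive semidefinite on the $L\fk$-primary vectors whose type is dual to a unitary positive energy representation $W$ of $LK$ at the complementary level}. The same holds after tensoring with the spinors of $L\fp$. Dividing by null vectors gives a Hilbert space, which plays the role of a multiplicity space for $W$. The theorem applies to every real form, and $\pi$ need not have a highest weight.

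Now take $\pi$ tempered, and keep those series of representations on which the Sugawara Hamiltonian is everywhere nonnegative. As $t$ runs through the conjugacy classes of $K$, only finitely many series survive. They form the spectrum of a $C^*$-algebra $C_r^*(LG,\tau)$. The loop Dirac operator acts on the multiplicity spaces, and its family index defines the upper map in the diagram
\begin{equation}\label{maindiagram}
\vcenter{\xymatrix@C=4pc{R^\tau(LK)\ar[r]^-{\DInd}\ar[d]_{\FHT}&K_\bullet(C_r^*(LG,\tau))\ar[d]^{\Phi}\\ K_K^\bullet(K,\tau)\ar[r]_-q&K_\bullet(\Gamma_0(\tau)\rtimes_r G).}}
\end{equation}
Here $\Phi$ is the pushforward from the conjugacy classes $G/G_t$. Our second main result, Theorem \ref{mainthm}, states that \emph{$\DInd$ is an isomorphism, the diagram commutes, and $\Phi$ is an isomorphism when $G$ is linear}. For $G=K$ this is the Freed--Hopkins--Teleman theorem.

We also obtain
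\begin{enumerate}
\item the classification of the \emph{discrete series} of $LG$, with an analogue of the Atiyah--Schmid theorem (Corollary \ref{discrete}), and
\item a \emph{lowest $LK$-type} bijection between the tempered positive energy representations of $LG$ with real infinitesimal character and the irreducible positive energy representations of $LK$ at a higher level (Theorem \ref{lowest}, under a linearity assumption).
\end{enumerate}
The second statement accounts for all the series in $C_r^*(LG,\tau)$, including those invisible to $K$-theory.

Since the conjecture does not define its terms, our definitions are part of the answer. We work with Lie algebra modules. The algebra $C_r^*(LG,\tau)$ is built from their ground states and is not a convolution algebra of $LG$. The Dirac operator is defined by its action in each module, and no Plancherel theorem for $LG$ is claimed.

The no-ghost theorem is proved by comparing a signature with an Euler characteristic in semi-infinite cohomology. This method is due to Frenkel, Garland and Zuckerman \cite{FGZ}, and the complex is the one used for coset models in \cite{KaS}. We compute the signature by deforming the level, following Wallach's proof \cite{W} of Vogan's unitarizability theorem \cite{V2}. For $SL(2,\RR)$ the unitarity of the coset goes back to Dixon, Peskin and Lykken \cite{DPL}; see also \cite{LZ}. The closest earlier work is that of Bj\"ornsson and Hwang \cite{BH1,BH2}. They applied the signature method to strings on $G/[K,K]$, for $G/K$ Hermitian and for antidominant highest weight modules, without spectral flow. The loop Dirac operator is taken from \cite{KS,Ld,KMP}. To compute its index we prove an estimate which confines its kernel to the ground states. We then use the Connes--Kasparov isomorphism for $G_t$, in the spirit of \cite{La}.

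Section \ref{compact} recalls the compact case. The no-ghost theorem is proved in \S\ref{noncompact}, the estimate in \S\ref{dirac}, and the main theorem in \S\ref{fht}. Appendix \ref{types} treats lowest $LK$-types.

\section{Recollections on the compact case}\label{compact}

\subsection{Notation}
Let $B=\langle\,,\rangle$ be an invariant symmetric form on $\fk_\CC$ which is positive on $i\fk$. Fix a maximal torus $T$ and positive roots. We identify $\ft_\RR=i\ft$ with its dual by $B$, so that the weight lattice $\Lambda$ lies in $\ft_\RR$. For another invariant form $\beta$ we write $\beta\xi$ for $\beta(\xi,\cdot)$. Put
\[\Delta=\{\xi\in\ft_\RR: 0\le\alpha(\xi)\le1\text{ for all }\alpha>0\},\qquad t_\xi=\exp(2\pi i\xi).\]
The stabilizer $\Omega\cong\pi_1(K)$ of $\Delta$ in the extended affine Weyl group acts freely on $\Delta$, and $\Delta/\Omega$ is the set of conjugacy classes of $K$.

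Fix $\xi\in\Delta$ and write $t=t_\xi$. The centralizer $K_t$ is connected. We denote its Weyl group by $\cW_t$, and take as its dominant chamber the tangent cone of $\Delta$ at $\xi$.

Let $U$ be a real representation of $K$ with a nondegenerate invariant symmetric form. Let $U_t$ be the fixed space of $t$, and $U^{(r)}\subset U_\CC$ its $e^{2\pi ir}$-eigenspace. Set $U_\pm=\bigoplus_{\pm r>0}U^{(r)}$, where the summand $U^{(r)}$ has degree $-r$. Define an invariant form, a unitary character of $\fk_t$ and a number by
\begin{gather*}
\beta_U(x,y)=\tfrac12\tr_U(xy),\qquad
\delta_U(x)=\tfrac12\sum_{0<r<1}(\tfrac12-r)\tr(x|U^{(r)}),\\
e_U(t)=\tfrac14\sum_{0<r<1}r(1-r)\dim U^{(r)}.
\end{gather*}
We write $S(U)$ for the spinors of $U$, and $\rho(U)$ for one of their weights. This is well defined modulo $\Lambda$, and $2\rho(U)\in\Lambda$. For a Lie algebra we take the half sum of positive roots. Then
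\begin{equation}\label{rho}
\rho(\fk_t)+\delta_\fk=\sum_{\alpha>0}\big(\tfrac12-\alpha(\xi)\big)\alpha=\rho(\fk)-\beta_\fk\xi .
\end{equation}

\subsection{Twisted affine algebras}
Let $\fl$ be $\fk$ or $\fg$. The formulas above also define a form $\beta_\fl$ on $\fl$ and a character $\delta_\fl$ of $\fl_t$. A \emph{positive energy $\widehat\fl_t$-module of level $\beta$} is a graded space $X=\bigoplus_{n\ge0}X_n$ with operators $x_r$ of degree $-r$, for $x\in\fl^{(r)}$, such that
\[[x_r,y_s]=[x,y]_{r+s}+r\,\delta_{r+s,0}\,\beta(x,y).\]
The degrees are real, with only finitely many below any bound. We require each $X_n$ to be a sum of finite dimensional unitary $\fk_t$-modules with finite multiplicities. We say that $X$ has \emph{finite type} if all $X_n$ are finite dimensional. A Hermitian form is \emph{invariant} if the $X_n$ are orthogonal and the adjoint of $x_r$ is $-\bar x_{-r}$. The module is \emph{unitary} if it has a positive definite invariant form.

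For $x$ of $T$-weight $\alpha$ and $m\in\ZZ$, the operators
\begin{equation}\label{flow}
x(m)=x_{m+\alpha(\xi)}+\delta_{m,0}\,\beta(\xi,x)
\end{equation}
satisfy the untwisted relations. So all these are modules over the same affine algebra, and $\xi$ specifies the energy grading. This identification is called spectral flow. The next two lemmas are standard, cf.\ \cite[\S3]{KMP}; we include the computations to fix the shifts.

\begin{lemma}\label{sugawara}
Suppose that $\kappa=\beta+\beta_\fl$ is nondegenerate, with dual form $\kappa^*$. Let $L_0^\fl$ be the Sugawara operator of the $x(m)$, and put
\[\sH_\fl=L_0^\fl-\xi(0)+\tfrac12\beta(\xi,\xi)-e_\fl(t)+\tfrac12\kappa^*(\rho(\fl),\rho(\fl)).\]
Then $[\sH_\fl,x_r]=-rx_r$. If $E\otimes\CC_{-\delta_\fl}\subset X$ is an $\fl_t$-submodule killed by $\fl_+$, and $E$ has infinitesimal character $\chi$, then $\sH_\fl$ acts on it by $\frac12\kappa^*(\chi,\chi)$.
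\end{lemma}

\begin{proof}
The commutator follows from \eqref{flow}. The first three terms form the Sugawara operator of the twisted algebra. It is independent of the logarithm of $\mathrm{Ad}_t$ used in \eqref{flow}, and acts on vectors killed by $\fl_+$ through a fixed central element of $\cU(\fl_t)$. We may therefore take $\xi$ in the fundamental alcove of $\fl_\CC$, and evaluate on a highest weight vector, of weight $\mu$ for the $x(0)$. Write $\rho=\rho(\fl)$. Then $e_\fl(t)=\rho(\xi)-\frac12\beta_\fl(\xi,\xi)$, and $L_0^\fl$ acts by $\frac12\kappa^*(\mu,\mu+2\rho)$. So $\sH_\fl$ acts by $\frac12\kappa^*(\mu+\rho-\kappa\xi,\mu+\rho-\kappa\xi)$. By \eqref{flow} and the analogue of \eqref{rho} for $\fl$, we have $\chi=\mu+\rho-\kappa\xi$.
\end{proof}

\begin{lemma}\label{fock}
The Fock module for the relations $\psi_r(u)\psi_s(v)+\psi_s(v)\psi_r(u)=\delta_{r+s,0}(u,v)$, where $u\in U^{(r)}$ and $v\in U^{(s)}$, is a positive energy $\widehat\fk_t$-module of level $\beta_U$ with $[x_r,\psi_s(u)]=\psi_{r+s}(xu)$. As a graded $\fk_t$-module it is $S(U_t)\otimes\CC_{\delta_U}\otimes\ext U_-$. It is unitary if $U$ is positive definite.
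\end{lemma}

\begin{proof}
Apply spectral flow to the untwisted Fock module. Only the character $\delta_U$ needs checking. For each weight $\alpha$ of $U$ with $a=\alpha(\xi)>0$, fill the modes $\psi^\alpha(-m)$ with $0\le m<a$. This produces a vector of degree zero. The pair $\pm\alpha$ contributes $(\lceil a\rceil-\frac12)\alpha$ to its untwisted weight, and $a\alpha$ to $\beta_U\xi$. The difference is the contribution of $\pm\alpha$ to $\delta_U$ if $a\notin\ZZ$, and to a weight of $S(U_t)$ if $a\in\ZZ$.
\end{proof}

\subsection{The Freed--Hopkins--Teleman theorem}
Let $\tau$ be the twist on $K$ given by a central extension of $LK$ which is admissible in the sense of \cite{FHT} and has form $B$. Fix a splitting over the constant loops. The fibre $\tau_t$ is the algebra of compact operators on a representation of level $B$. By \eqref{flow}, the zero modes $x_0$ act on that representation with $\ft$-weights in $\Lambda-\xi$.

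Let $\Lambda^\circ$ be the set of weights in the interior of $\Delta$. For $\lambda\in\Lambda^\circ$, let $W_\lambda$ be the unitary irreducible module of level $B-\beta_\fk$ and highest weight $\lambda-\rho(\fk)$. For every $\xi\in\Delta$ it is a positive energy $\widehat\fk_t$-module of finite type. By \eqref{rho}, its degree zero part is $E_\lambda\otimes\CC_{-\delta_\fk}$, where $E_\lambda$ is the irreducible $\fk_t$-module with infinitesimal character $\lambda-\xi$. The irreducible positive energy representations of $LK$ at this level are the sums $W_{[\lambda]}=\bigoplus_{\lambda'\in\Omega\lambda}W_{\lambda'}$. They form a basis of $R^\tau(LK)$.

\begin{theorem}[\cite{FHT}]\label{fhtthm}
The Dirac family defines an isomorphism $\FHT$ from $R^\tau(LK)$ onto $K_K^\bullet(K,\tau)$, which is concentrated in degree $\dim K$. Up to sign, $\FHT(W_{[\lambda]})$ is the pushforward of $E_\lambda$ along the inclusion $K/K_t\to K$.
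\end{theorem}

The last assertion is proved in \cite{FHT} for $\xi=\lambda$. For other $\xi$, move along the segment from $\lambda$ to $\xi$. This deforms $K/T\to K$ to the composite $K/T\to K/K_t\to K$, and the pushforward of the weight $\lambda-\xi$ along $K_t/T$ is $\pm E_\lambda$ by the Borel--Weil--Bott theorem.

\section{Positive energy modules in the noncompact case}\label{noncompact}

From now on $G$ is connected and semisimple, with finite centre and torsion-free fundamental group. The form $B$ is defined on $\fg$ and is a positive multiple of the Killing form on each simple ideal. Thus it is positive on $i\fk$ and on $\fp$. We fix a $G$-equivariant Dixmier--Douady bundle $\tau$ over $G$ whose restriction to $K$ is as in \S\ref{compact}. The positive twists in \cite[\S2.1]{FM} have this form. The centralizer $G_t=K_t\exp\fp_t$ is connected. The character $\delta_\fg=\delta_\fk+\delta_\fp$ vanishes on $\fp_t$, so it is unitary.

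\subsection{The induced modules}
Let $\pi$ be an irreducible unitary representation of the universal cover of $G_t$, with infinitesimal character $\chi$. We identify it with its space of $\fk_t$-finite vectors.

\begin{definition}
Let $V(\pi)=\cU(\fg_-)\otimes\pi\otimes\CC_{-\delta_\fg}$ be the $\widehat\fg_t$-module of level $-B-\beta_\fg$ induced from $\pi\otimes\CC_{-\delta_\fg}$, on which $\fg_+$ acts by zero. We call $\pi$ \emph{weakly good} if
\[r+\operatorname{Re}\langle\chi,\alpha\rangle\ge0\]
for all $r>0$ and all weights $\alpha$ of a Cartan subalgebra of $\fg_t$ in $\fg^{(-r)}$.
\end{definition}

For $t=1$ the condition says that $|\operatorname{Re}\langle\chi,\alpha\rangle|\le1$ for all roots. The inner product of $\pi$ extends uniquely to an invariant Hermitian form on $V(\pi)$. By Lemma \ref{sugawara},
\begin{equation}\label{energy}
\sH_\fg=n-\tfrac12\langle\chi,\chi\rangle\quad\text{on }V(\pi)_n .
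\end{equation}

Write $\ch X=\sum_nz^n[X_n]$ for the graded $\fk_t$-character of $X$. If $X$ has a nondegenerate invariant form, split each $X_n$ into positive and negative $\fk_t$-submodules and put $\sg X=\sum_nz^n([X_n^+]-[X_n^-])$. Both series are multiplicative under tensor product with spaces of finite type. Let $d_\pm=\sum_m(\pm1)^m\ch\ext^m\fk_-$.

\begin{proposition}\label{signature}
If $\pi$ is weakly good, then the form on $V=V(\pi)$ is nondegenerate, $V$ is irreducible, and
\[\sg V\cdot d_+=\ch V\cdot d_-=\ch(\pi\otimes\CC_{-\delta_\fg}\otimes\Sym\fp_-).\]
\end{proposition}

\begin{proof}
Suppose that the radical is nonzero. Its part of lowest degree $n>0$ is killed by $\fg_+$. By Kostant's theorem \cite{Ko}, the infinitesimal characters in the tensor product of $\pi$ with a finite dimensional module are of the form $\chi+\omega$, with $\omega$ a weight of that module. Comparing Lemma \ref{sugawara} with \eqref{energy}, we find a weight $\omega$ of $\cU(\fg_-)_n$ with
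\[n+\langle\chi,\omega\rangle+\tfrac12\langle\omega,\omega\rangle=0.\]
Adding up the defining inequalities gives $n+\operatorname{Re}\langle\chi,\omega\rangle\ge0$. Since $\omega$ is a sum of roots of $\fg$, this forces $\omega=0$ and then $n=0$, a contradiction. So the form is nondegenerate. A nonzero submodule is graded by \eqref{energy} and is not orthogonal to $V_0$, so it is all of $V$.

Now replace $B$ by $sB$, with $s\ge1$, keeping $t$ and $\pi$ fixed. The dual form is divided by $s$, so $\pi$ stays weakly good. Identify $\cU(\fg_-)$ with $\Sym\fg_-$ by symmetrization. On each $\fk_t$-isotypic subspace of $V_n$ we obtain a continuous family of nondegenerate forms on a finite dimensional space. Hence $\sg V$ is independent of $s$.

The pairing of $\Sym^m\fg_-\otimes\pi$ with $\Sym^{m'}\fg_-\otimes\pi$ is a polynomial in $s$. Each power of $s$ comes from a central term, which uses up at least two of the $m+m'$ factors. Rescale $\Sym^m\fg_-$ by $s^{-m/2}$ and let $s\to\infty$. Only complete contractions survive. The limit is the product of the inner product of $\pi$ with the form on $\Sym\fg_-$ in which $x_{-r}$ has norm square $r\langle\bar x,x\rangle$. This number is positive for $x\in\fp_\CC$ and negative for $x\in\fk_\CC$. The limit is therefore nondegenerate, and
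\[\sg V=\ch(\pi\otimes\CC_{-\delta_\fg}\otimes\Sym\fp_-)\cdot\sum_m(-1)^m\ch\Sym^m\fk_- .\]
The last factor is $d_+^{-1}$, while $\ch\Sym\fk_-=d_-^{-1}$.
\end{proof}

\subsection{A semi-infinite complex}
Let $\pi$ be weakly good, let $Z$ be a unitary positive energy $\widehat\fk_t$-module of finite type, and put $X=V(\pi)\otimes Z$. Let $W$ be a positive energy $\widehat\fk_t$-module of finite type such that $X\otimes W$ has level $-2\beta_\fk$. We define the space of \emph{primary vectors of type $W$} by
\[P(X,W)=(X^{\fk_+}\otimes W_0\otimes\CC_{2\delta_\fk})^{\fk_t}.\]

We recall from \cite{FGZ} the semi-infinite complex of $X\otimes W$ relative to $\fk_t$. The semi-infinite forms are the Fock module of $\fk\oplus\fk^*$, of level $2\beta_\fk$. By Lemma \ref{fock}, the forms killed by contraction with $\fk_t$ make up the space
\[F=\ext\fk_-\otimes\ext\fk_+^*\otimes\CC_{2\delta_\fk}.\]
Give $\fk_-$ and $\fk_+^*$ cohomological degrees $-1$ and $1$. The relative complex is
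\[C(W)=(X\otimes W\otimes F)^{\fk_t},\qquad Q=\sum_ic^iu_i-\tfrac12\sum_{i,j}c^ic^j\,b([u_i,u_j]').\]
Here $(u_i)$ is a homogeneous basis of $\fk_-\oplus\fk_+$, acting on $X\otimes W$, and the prime discards the component of degree zero. The operator $b(u_i)$ is exterior multiplication if $u_i\in\fk_-$ and contraction if $u_i\in\fk_+$. The operator $c^i$, attached to the dual basis vector, is contraction in the first case and exterior multiplication in the second. We have $Q^2=0$ because the total level is zero. The part $C(W)_n$ of total degree $n$ is a finite dimensional subcomplex. We write $H^j(W)$ for the cohomology.

Let $u\mapsto u^*$ be the antilinear anti-involution $x_r\mapsto-\bar x_{-r}$. The space $F$ has a nondegenerate Hermitian form in which $1$ has norm one, $b(u)^\dagger=b(u^*)$, and the $(c^i)^\dagger$ are attached to the basis dual to $(u_i^*)$. It pairs cohomological degrees $j$ and $-j$. Taking the adjoint of $Q$ just replaces the basis $(u_i)$ by $(u_i^*)$. Consequently $C(W)$ is dual to $C(W^h)$, where $W^h$ is the graded Hermitian dual of $W$. If $W$ is unitary, $Q$ is self-adjoint.

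\begin{proposition}\label{vanishing}
We have $H^j(W)=0$ for $j\ne0$. If $W$ is generated by $W_0$, the map $v\mapsto v\otimes1$ induces a surjection $P(X,W)\to H^0(W)$.
\end{proposition}

\begin{proof}
Filter $C(W)_n$ by the energy degree of the factor $\ext\fk_+^*$. Write $r^+=\max(r,0)$. A term $c^iu_i$ of mode $r$ raises this degree by $r^+$. A cubic term with modes $r,s$ raises it by $r^++s^+-(r+s)^+\ge0$, with equality exactly when $r$ and $s$ have the same sign. So the associated graded differential is the sum of the homology differential of $\fk_-$ with coefficients in $X\otimes W$ and the cohomology differential of $\fk_+$ with trivial coefficients. The spectral sequence begins with
\[E_1=\big(H_\bullet(\fk_-,X\otimes W)\otimes H^\bullet(\fk_+,\CC)\otimes\CC_{2\delta_\fk}\big)^{\fk_t}.\]
The module $V(\pi)$ is free over $\cU(\fk_-)$, hence so is $X\otimes W$. Thus $E_1$ vanishes in negative cohomological degrees. This proves the vanishing for $j<0$, and duality with $C(W^h)$ proves it for $j>0$.

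Let $\widetilde W=\cU(\fk_-)\otimes W_0$ be the induced module. Then $C(\widetilde W)$ contains the subcomplex $(X\otimes W_0\otimes\ext\fk_+^*\otimes\CC_{2\delta_\fk})^{\fk_t}$, whose differential is that of $\fk_+$-cohomology. The inclusion is an isomorphism on $E_1$, because $H_\bullet(\fk_-,X\otimes\widetilde W)=X\otimes W_0$. Therefore $H^0(\widetilde W)=P(X,W)$. If $\widetilde W\to W$ is onto, with kernel $W'$, then $H^1(W')=0$ and the long exact sequence finishes the proof.
\end{proof}

\begin{theorem}[No-ghost theorem]\label{noghost}
Let $\pi$ be unitary and weakly good, let $X=V(\pi)\otimes Z$ be as above, and let $W$ be unitary and generated by $W_0$. Then the form on $P(X,W)$ is positive semidefinite. The quotient $\cH(X,W)$ by its radical is isometric to $H^0(W)$, and
\[\sum_nz^n\dim\cH(X,W)_n=\big[\ch(\pi\otimes\CC_{\delta_\fk-\delta_\fp}\otimes\Sym\fp_-\otimes Z\otimes W)\cdot d_-\big]^{\fk_t},\]
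where $[\,\cdot\,]^{\fk_t}$ denotes the coefficient of the trivial module.
\end{theorem}

\begin{proof}
As a graded Hermitian $\fk_t$-module, $\fk_-\oplus\fk_+^*$ is the sum of a positive and a negative copy of $\fk_-$. Hence $\sg F=[\CC_{2\delta_\fk}]\,d_+d_-$, whereas the Euler characteristic of $F$ is $[\CC_{2\delta_\fk}]\,d_-^2$. For $Z$ and $W$ the series $\sg$ and $\ch$ coincide. By Proposition \ref{signature}, the signature and the Euler characteristic of $C(W)_n$ are therefore both equal to the coefficient of $z^n$ on the right side of the formula.

The image of $Q$ is isotropic and its orthogonal is $\ker Q$. So the cohomology carries a nondegenerate form with the same signature as $C(W)_n$. By Proposition \ref{vanishing} the cohomology is $H^0(W)_n$, and its dimension is the Euler characteristic. A form whose signature equals its dimension is positive definite. Finally, the surjection $P(X,W)\to H^0(W)$ preserves the forms.
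\end{proof}

The theorem extends additively to finite sums of such $\pi$.

\section{The Dirac operator}\label{dirac}

\subsection{Its square}
Let $S$ be the Fock module of $\fp$, and put $S_0=S(\fp_t)$. The levels of $V(\pi)$, $S$ and $W_\lambda$ add up to $-2\beta_\fk$. So for weakly good $\pi$ and $\lambda\in\Lambda^\circ$ we have a pre-Hilbert space
\[\cH(\pi,\lambda)=\cH(V(\pi)\otimes S,W_\lambda).\]
For each $r$ choose dual bases $(p_a)$ of $\fp^{(-r)}$ and $(p^a)$ of $\fp^{(r)}$, and define
\[D=i\sum_r\sum_a(p_a)_{-r}\,\psi_r(p^a)\quad\text{on }V(\pi)\otimes S.\]
This operator has degree zero, is symmetric, and commutes with the diagonal action of $\widehat\fk_t$. It therefore acts on $\cH(\pi,\lambda)$. When $\dim\fp$ is even, $S$ is $\ZZ/2$-graded and $D$ is odd. In degree zero it is the usual Dirac operator $D_0$ on
\begin{equation}\label{ground}
\cH(\pi,\lambda)_0=(\pi\otimes S_0\otimes E_\lambda)^{\fk_t}.
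\end{equation}

\begin{proposition}\label{square}
On $\cH(\pi,\lambda)_n$ we have $D^2=n+\frac12\big(|\lambda-\xi|^2-\langle\chi,\chi\rangle\big)$.
\end{proposition}

\begin{proof}
The Ramond relation for the coset \cite{KS}, \cite[\S4]{KMP} says that $D^2-(L_0^\fg+L_0^S-L_0^\fk)$ is a scalar. Here $L_0^S$ is the untwisted energy on $S$, and $L_0^\fk$ refers to the diagonal action, for which $\kappa=-B$. The terms $\xi(0)$ of Lemma \ref{sugawara} cancel in this combination, so
\[D^2=\sH_\fg+\deg_S-\sH_\fk+\text{const}.\]
Parthasarathy's formula \cite{P} gives $D_0^2=\frac12(|\zeta|^2-\langle\chi,\chi\rangle)$ on a $\fk_t$-type of $\pi\otimes S_0$ with infinitesimal character $\zeta$. By Lemma \ref{sugawara} the constant is therefore zero. The primary vectors in question have type $E_\lambda^*\otimes\CC_{-\delta_\fk}$, so $\sH_\fk$ acts on them by $-\frac12|\lambda-\xi|^2$. Now use \eqref{energy}.
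\end{proof}

\begin{remark}
For $t=1$, the space \eqref{ground} is the Fourier component at $\pi$ of the $L^2$-spinors on $G/K$ with coefficients in $V_\mu$, where $\mu=\lambda-\rho(\fk)$. The space $\cH(\pi,\lambda)$ is its counterpart for $LG/K$, with invariance under $\fk_+$ expressing holomorphy along the fibres $LK/K$. This is the meaning we give to the operator $\slashed\partial_{LG/K}\otimes V_\mu$ of \cite[Conjecture A.7]{FM}.
\end{remark}

\subsection{Tempered ground states}\label{tempered}
The space $\cH(\pi,\lambda)$ can be nonzero only if the $\ft$-weights of $\pi$ lie in $\xi+\rho(\fg_t)+\Lambda$. This condition prescribes a unitary character of $\pi_1(G_t)$. Let $\cA(\xi)$ be the corresponding twisted reduced $C^*$-algebra of $G_t$.

The component of $\xi$ in $[\fg_t,\fg_t]_\CC$ is rational, since it exponentiates into the finite centre of the derived group. So after twisting by a unitary character of $\fg_t$, our representations live on a finite cover of $G_t$. Harish-Chandra's theory \cite{HC} (see \cite{CCH} for the $C^*$-algebraic formulation) then shows that $\cA(\xi)$ is a direct sum indexed by conjugacy classes of pairs $(M,\sigma)$. Here $MAN$ is a cuspidal parabolic subgroup and $\sigma$ is a discrete series representation of $M$. Each summand embeds in $C_0(\fa^*,\mathcal K)$, where $\mathcal K$ denotes the compact operators, through the finite length representations
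\[\pi_{\sigma,\nu}=\mathrm{Ind}_{MAN}(\sigma\otimes e^{i\nu}),\qquad\nu\in\fa^*.\]

We may assume that $\ft\cap\fm$ is a Cartan subalgebra of $\fm$. Let $\chi_0\in i(\ft\cap\fm)$ be a Harish-Chandra parameter of $\sigma$. It is well defined up to $K_t$-conjugacy. The infinitesimal character of $\pi_{\sigma,\nu}$ is $\chi=\chi_0+i\nu$, and
\begin{equation}\label{casimir}
\langle\chi,\chi\rangle=|\chi_0|^2-|\nu|^2.
\end{equation}
Define $\eta\in\ft_\RR$ by requiring $\eta-\xi$ to be the dominant conjugate of $-\chi_0$. Collecting the finitely many series with given $\eta$, we obtain
\[\cA(\xi)=\bigoplus_\eta\cA(\xi,\eta).\]

Call $\eta\in\Delta$ \emph{adjacent} to $\xi$ if every function $\alpha+m$ which is negative at $\xi$ is negative at $\eta$. Here $m\in\ZZ$, and $\alpha$ is a weight of $T$ in $\fg_\CC$. For example, $\xi$ is adjacent to itself, and $\eta$ is adjacent to $0$ when $|\alpha(\eta)|<1$ for all $\alpha$. If $-r=\alpha(\xi)+m$, then $r+\alpha(\xi-\eta)=-\alpha(\eta)-m$. So for adjacent $\eta$ there is $\epsilon>0$ such that
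\begin{equation}\label{good}
r+\alpha(\chi_0)\ge\epsilon r\quad\text{for all }r>0\text{ and all weights $\alpha$ of }\fg^{(-r)}.
\end{equation}
In particular, all irreducible representations of $\cA(\xi,\eta)$ are weakly good.

\subsection{The estimate}

\begin{lemma}\label{ktypes}
The infinitesimal character of any $\fk_t$-type $E$ of $\pi_{\sigma,\nu}\otimes S_0$ has a representative $\zeta\in\ft_\RR$ with $\langle\zeta,\chi_0\rangle\ge|\chi_0|^2$.
\end{lemma}

\begin{proof}
Let $\fk_M=\fk_t\cap\fm$, and let $\fq$ be its orthogonal complement in $\fk_t$. As a $\fk_M$-module, $\fp_t\cong(\fp\cap\fm)\oplus\fa\oplus\fq$. By Frobenius reciprocity, $E\otimes S(\fq)$ contains a $\fk_M$-type $E'$ of $\sigma\otimes S(\fp\cap\fm)$. The assertion depends only on the conjugacy class of $\chi_0$. So we may assume that $E'$ comes from the constituent of $\sigma|_{M_0}$ with parameter $\chi_0$.

Order the roots of $\fm$ by $\chi_0$, and let $\rho_c,\rho_n$ be the compact and noncompact half sums. The highest weight of each $\fk_M$-type of that constituent is $\chi_0+\rho_n-\rho_c$ plus a sum of positive roots \cite{AS}. Each weight of $S(\fp\cap\fm)$ is $-\rho_n$ plus such a sum. Hence the dominant infinitesimal character $\zeta'$ of $E'$ satisfies $\langle\zeta',\chi_0\rangle\ge|\chi_0|^2$. Now $\zeta'$ is a weight of $E'\otimes S(\fk_M)$, so it is the restriction of a weight of $E\otimes S(\fk_t)$. All weights of the latter module lie in the convex hull of the representatives of the infinitesimal character of $E$. One of these representatives has the required property.
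\end{proof}

\begin{proposition}\label{estimate}
Let $\pi_{\sigma,\nu}$ be a representation of $\cA(\xi,\eta)$.
\begin{enumerate}
\item Let $\lambda\in\Lambda$ with $\lambda-\xi$ strictly dominant, and let $E_\lambda$ be the $\fk_t$-type with this infinitesimal character. On $(\pi_{\sigma,\nu}\otimes S_0\otimes E_\lambda)^{\fk_t}$ we have $D_0^2\ge\frac12|\nu|^2+\frac12|\lambda-\eta|^2$.
\item If $\eta$ is adjacent to $\xi$ and $\lambda\in\Lambda^\circ$, then on $\cH(\pi_{\sigma,\nu},\lambda)_n$ we have
\[D^2\ge\epsilon n+\tfrac12|\nu|^2+\tfrac12|\lambda-\eta|^2 .\]
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that the space in (2) is nonzero. Then $E_\lambda^*$ occurs in $E\otimes(\cU(\fg_-)\otimes\ext\fp_-)_n$ for some type $E$ of $\pi_{\sigma,\nu}\otimes S_0$. Take $\zeta$ as in Lemma \ref{ktypes}. There is a weight $\omega$ of $(\cU(\fg_-)\otimes\ext\fp_-)_n$ with $\zeta+\omega\in\cW_t(\xi-\lambda)$. Thus
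\[|\lambda-\xi|^2-|\chi_0|^2=|\zeta+\omega-\chi_0|^2+2\langle\zeta-\chi_0,\chi_0\rangle+2\langle\omega,\chi_0\rangle .\]
The first term is at least $|\lambda-\eta|^2$, since $\chi_0\in\cW_t(\xi-\eta)$ and both $\lambda-\xi$ and $\eta-\xi$ are dominant. The second is nonnegative. By \eqref{good}, $n+\langle\omega,\chi_0\rangle\ge\epsilon n$. Proposition \ref{square} and \eqref{casimir} now give (2). The same computation with $n=0$ and $\omega=0$, together with Parthasarathy's formula, gives (1).
\end{proof}

\section{The Freed--Hopkins--Teleman theorem for $G$}\label{fht}

\subsection{The tempered dual of $LG$}
By \eqref{energy} and \eqref{casimir}, the lowest eigenvalue of the Sugawara Hamiltonian $\sH_\fg$ on $V(\pi_{\sigma,\nu})$ is $\frac12(|\nu|^2-|\chi_0|^2)$. It is nonnegative for all $\nu$ exactly when $\chi_0=0$, that is, when $\eta=\xi$.

\begin{definition}
The \emph{tempered positive energy representations} of $LG$ attached to $\tau$ are the modules $V(\pi)$, where $\pi$ is an irreducible representation of some $\cA(\xi,\xi)$. Choosing one $\xi$ in each $\Omega$-orbit, we put
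\[C_r^*(LG,\tau)=\bigoplus_{\xi\in\Delta/\Omega}\cA(\xi,\xi).\]
\end{definition}

These modules are irreducible by Proposition \ref{signature}. The sum is finite, for the following reason. The hyperplanes $\alpha+m=0$ of \S\ref{tempered} cut $\Delta$ into bounded facets, finitely many modulo $\Omega$. The facet of $\xi$ is parallel to the rational subspace $\mathfrak z$ of elements of $\ft_\RR$ that commute with $\fg_t$. If $\cA(\xi,\xi)\neq0$, then $\mathfrak z$ acts by zero in its representations. So the projection of $\xi$ to $\mathfrak z$ lies in the projection of $\frac12\Lambda$, which is discrete.

\begin{proposition}\label{block}
Let $\eta$ be adjacent to $\xi$. If $\eta\notin\Lambda^\circ$, then $K_\bullet(\cA(\xi,\eta))=0$. If $\eta\in\Lambda^\circ$, this group is infinite cyclic, lies in degree $\dim\fp$, and is generated by the class $\DInd_{G_t}(E_\eta)\in K_\bullet(\cA(\xi))$.
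\end{proposition}

\begin{proof}
By the Connes--Kasparov isomorphism \cite{CEN}, $K_\bullet(\cA(\xi))$ lies in degree $\dim\fp_t\equiv\dim\fp \pmod 2$, and has a basis consisting of the indices $\DInd_{G_t}(E_\lambda)$ of the operators $D_0$ in Proposition \ref{estimate}(1). That operator is invertible over $\cA(\xi,\eta')$ for every $\eta'\ne\lambda$. So the basis element labelled by $\lambda$ lies in the summand $K_\bullet(\cA(\xi,\lambda))$. Finally, for adjacent $\eta$, the vector $\eta-\xi$ is strictly dominant exactly when $\eta$ is interior to $\Delta$.
\end{proof}

\subsection{Dirac induction}

\begin{proposition}\label{module}
Let $\eta$ be adjacent to $\xi$, let $\cA=\cA(\xi,\eta)$, and let $\lambda\in\Lambda^\circ$. There is an unbounded Kasparov $(\CC,\cA)$-module, of parity $\dim\fp$, whose fibre at each irreducible $\pi$ is the completion of $\bigoplus_{\lambda'\in\Omega\lambda}\cH(\pi,\lambda')$ with the operator $D$. Its index is $\DInd_{G_t}(E_\eta)$ if $\eta\in\Omega\lambda$, and zero otherwise.
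\end{proposition}

\begin{proof}
Fix $n$ and $\lambda'$. The complex $C(W_{\lambda'})_n$ has the form $(Y\otimes\pi)^{\fk_t}$, where $Y$ is a finite dimensional $\fk_t$-module independent of $\pi$. Give $Y$ an invariant positive inner product compatible with the gradings. Let $J$ be the operator expressing the indefinite form in terms of the resulting inner product. The operators $Q$, $D$ and $J$ are given by elements of $(\End Y\otimes\cU(\fg_t))^{\fk_t}$ that do not depend on $\pi$.

Consider the Hilbert $\cA$-module $\cC=(Y\otimes\cA)^{K_t}$. Its fibre at $\pi_{\sigma,\nu}$ is a finite dimensional space independent of $\nu$, on which any such element $u$ acts polynomially in $\nu$. For $\varphi\in C_c[0,\infty)$, the function $\varphi(|\nu|)$ is a central multiplier of $\cA$ by \eqref{casimir}. Moreover $\varphi(|\nu|)u$ is a compact operator on $\cC$. Indeed, take an approximate identity of smooth compactly supported functions $f_j$. The compressions of $uf_j$ to $\cC$ are compact, and converge to $u$ locally uniformly in $\nu$.

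By Proposition \ref{vanishing}, the rank of $Q$ is determined by the dimensions of the terms of the complex, so it is independent of $\nu$. Let $Q^*$ be the adjoint for the positive inner product, and $\Pi$ the projection onto the kernel of $QQ^*+Q^*Q$. Over each compact set of $\nu$, this operator has a uniform spectral gap at zero, so $\Pi$ is a continuous function of it. Hence $\Pi$ is an adjointable projection on $\cC$.

By Theorem \ref{noghost}, $R=\Pi J\Pi$ is positive definite on the range of $\Pi$ in every fibre. Put
\[\cD=R^{1/2}\,\Pi D\Pi\,R^{-1/2}\]
on the elements of $\Pi\cC$ with compact support in $\nu$. The fibre of $(\Pi\cC,\cD)$ at $\pi$ is isometric to $(\cH(\pi,\lambda')_n,D)$. In particular $\cD$ is symmetric, and by Proposition \ref{square} its square is $\frac12|\nu|^2$ plus a constant. So $\cD\pm i$ have dense range, and the closure of $\cD$ is regular and self-adjoint with compact resolvent.

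Now take the direct sum over $n$ and $\lambda'$. By Proposition \ref{estimate}(2), the norms of the resolvents tend to zero, so the sum has compact resolvent. By the same estimate, the operator is invertible on the complement of the summand with $n=0$ and $\lambda'=\eta$. On that summand it is the operator $D_0$ of \eqref{ground}.
\end{proof}

\begin{definition}
\emph{Dirac induction} $\DInd\colon R^\tau(LK)\to K_{\dim G/K}(C_r^*(LG,\tau))$ sends $W_{[\lambda]}$ to the sum of these indices over the algebras $\cA(\xi,\xi)$.
\end{definition}

\subsection{Pushforward from conjugacy classes}
Let $f\colon Y\to Y'$ be a smooth map of $G$-manifolds carrying equivariant Dixmier--Douady bundles $\vartheta$ and $\vartheta'$. A $K$-equivariant twisted orientation of $f$ determines a Gysin class in $KK^K_\bullet(\Gamma_0(\vartheta),\Gamma_0(\vartheta'))$, and these classes compose functorially \cite{CS,TX}. By Kasparov's theorem \cite[\S5]{Ka}, restriction is an isomorphism $\gamma KK^G\to KK^K$, where $\gamma$ is his idempotent. Lifting the Gysin class and applying descent, we get functorial maps
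\[f_!\colon K_\bullet(\Gamma_0(\vartheta)\rtimes_rG)\to K_\bullet(\Gamma_0(\vartheta')\rtimes_rG).\]
If $Y$ is proper and $f$ has a $G$-equivariant Gysin class, that class is the lift, since $\gamma$ acts as the identity on proper algebras.

Apply this to the inclusion $\iota\colon G/G_t\to G$ of the conjugacy class of $t$, whose normal space at $t$ is $\fg_t$. Give $G/G_t$ the bundle induced from the compact operators on a projective representation of $G_t$ with weights in $-\xi+\rho(\fg_t)+\Lambda$. By Green's imprimitivity theorem, its crossed product is Morita equivalent to $\cA(\xi)$. Since $G/G_t$ retracts $K$-equivariantly onto $K/K_t$, an orientation of $\iota$ amounts to a sign and an identification of central extensions of $K_t$. The fibre $\tau_t$ corresponds to the weights $\Lambda-\xi$, and the spinors of $\fg_t$ to $\rho(\fg_t)+\Lambda$. So there is a unique identification compatible with the actions of $\fk_t$. We obtain
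\[\iota_!\colon K_\bullet(\cA(\xi))\to K_{\bullet+\dim G}(\Gamma_0(\tau)\rtimes_rG),\]
and define $\Phi$ to be the sum of the restrictions of these maps to the groups $K_\bullet(\cA(\xi,\xi))$.

The map $q$ of \cite[\S2.3]{FM} is the Thom isomorphism for $K\subset G$ followed by the assembly map. In the present notation it is $m_!$, where
\[m\colon G\times_KK\hookrightarrow G\times_KG\cong G/K\times G\to G,\qquad[g,k]\mapsto gkg^{-1}.\]
The space $\fp$ occurs twice here, as a normal space and as a fibre. We orient $m$ by the canonical spin structure of $\fp\oplus\fp$.

\begin{proposition}\label{commutes}
For all $\xi\in\Delta$ and $\lambda\in\Lambda^\circ$ we have $\iota_!\,\DInd_{G_t}(E_\lambda)=\pm\, q(\FHT(W_{[\lambda]}))$.
\end{proposition}

\begin{proof}
Consider the commutative square of $G$-manifolds
\[\xymatrix{G/K_t\ar[r]^p\ar[d]_j&G/G_t\ar[d]^\iota\\ G\times_KK\ar[r]_-m&G,}\]
where $j(gK_t)=[g,t]$. Twist $G/K_t$ by the weights $-\xi+\rho(\fk_t)+\Lambda$, so that $E_\lambda$ defines a class in the $K$-theory of its crossed product. Orient $p$ and $j$ by the spinors of $\fp_t$ and $\fk_t$. All four orientations are compatible with the actions of $\fk_t$, so $\iota_!p_!=\pm m_!j_!$.

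The Gysin class of $p$ is induced from the Dirac element of $G_t/K_t$. Hence $p_!$ is $\DInd_{G_t}$ under Green's equivalence. Likewise $j$ is induced from $K/K_t\to K$, so $j_!E_\lambda=\pm\FHT(W_{[\lambda]})$ by Theorem \ref{fhtthm}.
\end{proof}

\begin{theorem}\label{mainthm}
Let $G$ be a connected semisimple Lie group with finite centre and torsion-free fundamental group, and let $\tau$ be a twist as in \S\ref{noncompact}.
\begin{enumerate}
\item Dirac induction $\DInd\colon R^\tau(LK)\to K_{\dim G/K}(C_r^*(LG,\tau))$ is an isomorphism, and the other $K$-group vanishes.
\item The conjugacy classes can be oriented so that the diagram \eqref{maindiagram} commutes.
\item If $G$ is linear, then $\Phi\colon K_\bullet(C_r^*(LG,\tau))\to K_{\bullet+\dim G}(\Gamma_0(\tau)\rtimes_rG)$ is an isomorphism.
\end{enumerate}
All three statements remain true if any nonzero summands $\cA(\eta,\eta)$ are replaced by algebras $\cA(\xi,\eta)$ with $\eta$ adjacent to $\xi$.
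\end{theorem}

\begin{proof}
By Proposition \ref{block}, the $K$-theory is free, with one generator for each $\Omega$-orbit in $\Lambda^\circ$. By Proposition \ref{module}, the generator for $\Omega\lambda$ is $\DInd(W_{[\lambda]})$. This proves (1). Proposition \ref{commutes} gives (2) up to a sign on each generator. Each summand carries at most one generator, so the sign can be absorbed in the orientation used for that summand. For linear $G$ the map $q$ is an isomorphism by \cite[Theorem 2.3]{FM}, and (3) follows. The three propositions were proved for all adjacent pairs, which gives the last assertion.
\end{proof}

\subsection{Discrete series and examples}
By the \emph{discrete series} of $LG$ we mean the isolated points of the spectrum of $C_r^*(LG,\tau)$.

\begin{corollary}\label{discrete}
The discrete series is empty unless $G$ and $K$ have equal rank. In that case it is indexed by the $\Omega$-orbits of those $\lambda\in\Lambda^\circ$ for which $\alpha(\lambda)\notin\ZZ$ for all roots $\alpha$ of $G$. On the module labelled by $\lambda$, the Dirac operator coupled to $W_{[\lambda']}$ has one dimensional kernel if $[\lambda']=[\lambda]$, and is invertible otherwise.

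If $G$ is linear, each such orbit contains a $\lambda$ with $|\alpha(\lambda)|<1$ for all roots. The same statement about kernels then holds for the untwisted module $V(\pi)$, where $\pi$ is the discrete series representation of $G$, or of a double cover, with Harish-Chandra parameter $-\lambda$.
\end{corollary}

\begin{proof}
A point of the spectrum of $\cA(\xi,\xi)$ is isolated exactly when $\fa=0$. Then $\chi_0=0$ is regular for $\fg_t$. So $G_t=T$, $\pi$ is trivial, and $\xi\in\Lambda$. The converse is clear. The kernels are given by Propositions \ref{square} and \ref{estimate} and by \eqref{ground}.

If $G$ is linear, its coroots lie in the integral lattice of $T$. A shortest logarithm $\lambda$ of an element of $T$ therefore satisfies $|\alpha(\lambda)|\le1$, and in our case equality is excluded. Conjugate $\lambda$ to be dominant for $K$. It is then adjacent to $0$, and Proposition \ref{estimate} applies with $\xi=0$. The space \eqref{ground} is one dimensional by \cite{AS}.
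\end{proof}

\begin{example}
Let $G$ be complex and simply connected. Then $\fp$ and $\fk$ have the same weights, so every $\lambda\in\Lambda^\circ$ is adjacent to $0$. The algebra $\cA(0,\lambda)$ consists of one unitary principal series, and is Morita equivalent to $C_0(\fa^*)$. Thus $K_\bullet(\Gamma_0(\tau)\rtimes_rG)$ has a basis given by the families of untwisted modules induced from these principal series, and $\DInd(W_\lambda)$ is, up to sign, the Bott class of the family labelled by $\lambda$. This realizes the labelling by weights in \cite[Example A.6]{FM} by representations of the loop algebra.
\end{example}

\begin{example}\label{sl2}
Let $G=SL(2,\RR)$ and $B(x,y)=k\tr(xy)$ with $k\ge1$. The weight $l\in\ZZ$ satisfies $\alpha(l)=l/k$, and $\Omega$ translates by multiples of $2k$. So $R^\tau(LK)$ has rank $2k$. There are $2k-2$ discrete series representations, labelled by $0<|l|<k$. At each of $t=1$ and $t=-1$, the algebra $\cA(\xi,\xi)$ consists of the even and the odd principal series of $G$, and the odd one contributes a generator.

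With $|l|=2j-1$ and $k'=k+2$, the discrete series is described by $\frac12<j<\frac{k'-1}2$. This is the range found by Maldacena and Ooguri \cite{MO} for the Wess--Zumino--Witten model of level $k'$. The summand at $t=-1$ corresponds to their spectrally flowed continuous series.
\end{example}

\begin{appendix}
\section{Lowest $LK$-types}\label{types}

In this appendix we assume that the covers of the groups $G_t$ in \S\ref{tempered} can be taken linear. This holds if $G$ is complex. It also holds if $G$ is linear and $B(\alpha^\vee,\alpha^\vee)$ is even for all coroots of $\fg_\CC$, since $\xi+\rho(\fg_t)$ is then algebraically integral for $\fg_t$.

Call a $\fk_t$-type \emph{fine} if its dominant infinitesimal character $\zeta$ satisfies
\begin{equation}\label{fine}
\langle\zeta,x\rangle\le\tfrac14\sum_\alpha|\alpha(x)|\quad\text{for all dominant }x\in\ft_\RR,
\end{equation}
where $\alpha$ runs through the weights of $\fp_{t,\CC}$. This says that Vogan's parameter $\lambda_a$ of the type is zero, cf.\ \cite[\S\S1--2]{SV}. The condition is invariant under duality. We use the following case of Vogan's theorem \cite{V1}, \cite[Theorem 1.2]{V3}: \emph{every irreducible tempered representation with infinitesimal character zero contains exactly one fine type, with multiplicity one, and this gives a bijection between such representations and fine types.}

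We now take $Z=\CC$ in Theorem \ref{noghost}. Put $B'=B+\beta_\fp$ on $\fk$. Let $\Lambda'$ be the set of $\mu\in\rho(\fp)+\Lambda$ such that $\mu=B'y$ with $y$ interior to $\Delta$. For $\mu\in\Lambda'$, let $W'_\mu$ be the unitary irreducible module of level $B'-\beta_\fk$ and highest weight $\mu-\rho(\fk)$. The coset Hamiltonian $L=L_0^\fg-L_0^\fk$ acts on $\cH(V(\pi),W'_\mu)$.

\begin{theorem}\label{lowest}
Let $\mu\in\Lambda'$. Among all pairs $(\xi,\pi)$, with $\xi\in\Delta$ and $\pi$ an irreducible representation of $\cA(\xi,\xi)$, exactly one minimizes the lowest eigenvalue of $L$ on $\cH(V(\pi),W'_\mu)$. This eigenvalue is simple. The resulting map is a bijection from $\Lambda'$ onto the set of pairs with $\nu=0$.
\end{theorem}

\begin{proof}
The action of $\widehat\fk_t$ on $V(\pi)$ has $\kappa=-B'$. By Lemma \ref{sugawara}, $L$ acts in degree $n$ by
\[n+\tfrac12|\nu|^2+g(\xi)+c,\qquad g(\xi)=\tfrac12B'(\xi-y,\xi-y)+e_\fp(t_\xi),\]
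where $c$ is independent of $(\xi,\pi)$. Let $\ell$ be the piecewise linear function which agrees with $a^2$ at the integers. Summing over the weights of $\fp_\CC$, we have
\[\tfrac12\beta_\fp(\xi,\xi)+e_\fp(t_\xi)=\tfrac14\sum_\alpha\ell(\alpha(\xi)).\]
So $g$ is strictly convex and proper, and has a unique minimum on $\Delta$. Its one-sided derivative at $\xi$ in the direction $x$ is
\[-\langle\zeta,x\rangle+\tfrac14\sum_\alpha|\alpha(x)|,\qquad\zeta=\mu-B'\xi-\delta_\fp,\]
where now $\alpha$ runs through the weights of $\fp_{t,\CC}$.

On the other hand $\cH(V(\pi),W'_\mu)_0=(\pi\otimes E)^{\fk_t}$, where $E$ has infinitesimal character $\zeta$. By the proof of Lemma \ref{fock}, the condition $\mu\in\rho(\fp)+\Lambda$ says exactly that $E^*$ has weights in $\xi+\rho(\fg_t)+\Lambda$. Comparing the derivative with \eqref{fine}, we see that $\xi$ minimizes $g$ if and only if $E$ is fine. In that case exactly one $\pi$ with $\nu=0$ contains $E^*$, and it does so once. This proves the first two assertions. The map is injective, since $\xi$ and the fine type of $\pi$ determine $\mu$.

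Conversely, take a pair with $\nu=0$. Let $\zeta$ be the dominant infinitesimal character of the dual of its fine type, and define $\mu=\zeta+B'\xi+\delta_\fp=B'y$. It remains to show that $y$ is interior to $\Delta$. Since $\delta_\fp$ is a character, $y-\xi$ is strictly dominant. So $y$ lies strictly on the inner side of each wall through $\xi$. Let $s$ be the reflection in any other wall of $\Delta$. Distinct simple affine roots have nonpositive inner products, so $s\xi-\xi$ is dominant. By \eqref{fine} and strict convexity, $g(s\xi)>g(\xi)$. As $e_\fp$ is a class function, $y$ is closer to $\xi$ than to $s\xi$ in the metric $B'$. Hence $y$ lies strictly on the inner side of this wall too.
\end{proof}

In Example \ref{sl2}, the set $\Lambda'/\Omega$ has $2k+4$ elements. They correspond to the $2k-2$ discrete series representations and, at each of $t=\pm1$, to the spherical principal series with $\nu=0$ and the two limits of discrete series.
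\end{appendix}

\end{document}
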